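\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{questions}[theorem]{Questions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\fbox{Step~#1.}~~}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Curvature, entropy and the Extended Courant property]{Curvature, entropy and the Extended Courant property on closed surfaces}
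\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Sums of eigenfunctions, Nodal domain, Courant--Herrmann conjecture, Geodesic flow, Patchworking.}
\subjclass[2020]{58J50, 35P20, 14P25, 53D25.}

\begin{abstract}
The Extended Courant property, or Courant--Herrmann conjecture, asks that sums of the first $n$ eigenfunctions have no more than $n$ nodal domains. On closed surfaces, the known counterexamples are special metrics. We prove that the property fails for \emph{every} smooth metric on a closed surface of negative Euler characteristic, and more generally whenever the geodesic flow has positive topological entropy. It also fails as soon as the Gauss curvature is negative at one non-focal point. In each case there is $\eps>0$ such that, for all large $n$, some sum of the first $n$ eigenfunctions has more than $(1+\eps)n$ nodal domains. We deduce that a real analytic closed surface, other than a sphere or a projective plane, satisfies the conjectured bound at every gap of its spectrum if and only if it is flat. The proof combines Viro's patchworking with a Klein--Gordon equation of imaginary mass. The positive results, for flat surfaces and for the round sphere, are proved in Appendix~A.
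\end{abstract}

\maketitle

\section{Introduction}\label{S-int}

Let $M$ be a closed connected surface with a $C^\infty$ Riemannian metric. We write $|M|$ for its area, $\chi(M)$ for its Euler characteristic, and
\[
0=\lambda_1<\lambda_2\le\lambda_3\le\cdots
\]
for the eigenvalues of $-\Delta$, repeated according to multiplicity. The \emph{nodal domains} of a continuous real function $w$ are the components of $\{w\ne0\}$, and $\beta_0(w)$ is their number.

\begin{theorem}[Courant, {\cite[Chap.~VI]{CH}}]
If $u\neq0$ and $-\Delta u=\lambda_nu$, then $\beta_0(u)\le n$.
\end{theorem}

A footnote in \cite[p.~454]{CH} announces a stronger statement, which is also known as the Courant--Herrmann conjecture \cite{GZ}.

\begin{conjecture}[Extended Courant property]\label{C-ECP}
If $w\ne0$ is a sum of eigenfunctions with eigenvalues at most $\lambda_n$, then $\beta_0(w)\le n$.
\end{conjecture}

In dimension one this is a theorem of Sturm. Arnold observed that it holds on the round $\R\mathrm P^2$, and Viro showed that it fails on the round $\R\mathrm P^3$, see \cite{Arn,Vir79}. Leydold's work \cite{Ley} covers even and odd functions on the round $\mathbb S^2$. Two-dimensional counterexamples, among them polygons and surfaces with cracks, were found by B\'erard and Helffer \cite{BH1,BH2}. Buhovsky, Logunov and Sodin \cite{BLS} constructed a smooth metric on the torus for which $\beta_0(w)$ can be infinite. B\'erard, Charron and Helffer \cite{BCH} did the same near the flat torus and near the round sphere, and gave real analytic counterexamples on the torus. These metrics have a circle symmetry, and are designed so as to have special eigenfunctions. For an arbitrary metric, a bound of order $n$ holds for the number of deep nodal domains, and that order is attained \cite{BPPPSS}. The constants in \cite{BPPPSS} are not specified, so this does not decide Conjecture~\ref{C-ECP} on any given surface.

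\begin{questions}\label{Q}
The examples above leave open what it is, in the geometry of a surface, that makes the property true or false.
\begin{enumerate}
\item Does every closed surface carry some metric for which Conjecture~\ref{C-ECP} holds? Does it hold for hyperbolic metrics?
\item Which metrics on the torus satisfy it?
\item Does it impose a local condition on the metric?
\end{enumerate}
\end{questions}

For $\mu>0$, let $V_\mu$ be the real span of the eigenfunctions with eigenvalue at most $\mu^2$. Set
\[
N(\mu)=\dim V_\mu,\qquad \beta(\mu)=\sup_{0\ne w\in V_\mu}\beta_0(w),\qquad
\cR(M)=\liminf_{\mu\to\infty}\frac{\beta(\mu)}{N(\mu)} .
\]
The inequality $\beta(\mu)\le N(\mu)$ is Conjecture~\ref{C-ECP} for the indices $n$ with $\lambda_n<\lambda_{n+1}$. By Weyl's law, $N(\mu)\sim|M|\mu^2/4\pi$. Taking $\mu=\sqrt{\lambda_n}-1$, we see that $\cR(M)>1$ is a strong form of failure. There is then $\eps>0$ such that, for \emph{every} large $n$ and every choice of eigenbasis, some combination of the first $n$ eigenfunctions has more than $(1+\eps)n$ nodal domains. We shall see that $\cR(M)\ge1$ for all $M$ (Corollary~\ref{C-one}).

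\medskip

Our first result answers Question~\ref{Q}(1) in the negative.

\begin{theorem}\label{T-entropy}
If the geodesic flow of $M$ has positive topological entropy, then $\cR(M)>1$. In particular, $\cR(M)>1$ for every smooth metric on a closed surface with $\chi(M)<0$.
\end{theorem}

A point $p$ is called \emph{non-focal} if the unit vectors at $p$ whose geodesics come back to $p$ form a set of measure zero. This is a standard condition in spectral asymptotics, see \cite{SZ}. It holds at every point if the metric is real analytic and $\chi(M)\le0$ (Lemma~\ref{L-focal}). The second result concerns Question~\ref{Q}(3).

\begin{theorem}\label{T-curv}
Let $p$ be a non-focal point. Assume that some unit speed geodesic issued from $p$ carries a normal Jacobi field $J$ with $J(0)=0$, $|J'(0)|=1$, and $|J(t)|>t$ for some $t>0$. Then $\cR(M)>1$. This applies in particular if the Gauss curvature is negative at $p$.
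\end{theorem}

The theorem also applies to some convex surfaces, for instance to every ellipsoid with three distinct axes (Corollary~\ref{C-hyp}). The third result is a rigidity theorem. It answers Question~\ref{Q}(2) for real analytic metrics, up to the convention on multiple eigenvalues (Remark~\ref{R-mult}).

\begin{theorem}\label{T-flat}
Assume that $\chi(M)\le0$. If $\chi(M)=0$, assume also that the metric is real analytic or, more generally, that $M$ has a non-focal point. The following assertions are equivalent.
\begin{enumerate}
\item $\beta(\mu)\le N(\mu)$ for all $\mu>0$.
\item $\cR(M)=1$.
\item $M$ is a flat torus or a flat Klein bottle.
\end{enumerate}
\end{theorem}

The idea of the proof is as follows. At the scale $1/\mu$, the elements of $V_\mu$ can imitate any function whose frequencies lie in the unit disc. This yields $(1-o(1))N(\mu)$ nodal domains, which is not enough. We therefore give up all control of $w$ in a small ball $B(p,a)$. Outside the ball, $w$ can then oscillate faster than $\mu$. At a point $x$, each geodesic from $x$ to $p$ adds a pair of bumps to the disc of available frequencies. In flat space, the area of the bumps exactly compensates for the loss of the ball. The height of a bump depends only on the length $t$ of the geodesic, whereas its width is $a/|J(t)|$. If $|J(t)|>t$, the set of frequencies is not convex, and such a set produces more nodal domains than its area predicts.

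\medskip

Sections~\ref{S-poly} and \ref{S-trig} construct the local models. Section~\ref{S-ball} transplants them to $M$. Section~\ref{S-main} compares the gain with the loss, and contains the proofs of the three theorems. Section~\ref{S-fin} describes what remains open. Appendix~\ref{A-flat} gives the upper bounds for flat surfaces and for the round sphere.

\section{Polynomials with prescribed exponents}\label{S-poly}

We only count nodal domains which survive a uniform perturbation. An \emph{island} of a continuous function $f$ is a closed topological disc such that $f$ has a constant nonzero sign on its boundary, and the opposite sign at some interior point. The island has \emph{depth} at least $\delta$ if $|f|\ge\delta$ on the boundary and at one such point. It is then an island of every function which differs from $f$ by less than $\delta$ on it. An island contains a nodal domain, so that $k$ disjoint islands give $\beta_0(f)\ge k$.

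For a finite set $A\subset\Z^2$, let $b(A)$ be the supremum of the number of disjoint islands in $(\R\setminus\{0\})^2$ of a real Laurent polynomial with exponents in $A$. This quantity increases with $A$ and is invariant under translations of $A$. The next lemma is an elementary case of the constructions of Harnack and Viro, see \cite{Vir}.

\begin{lemma}\label{L-blocks}\leavevmode
\begin{enumerate}
\item If $m\ge2$ is even, then $b(\{0,\dots,m\}^2)\ge(m-1)^2$.
\item If $(u,v)$ is a basis of $\Z^2$ and $A=\{0,u,\dots,2mu\}\cup\{0,v,\dots,2nv\}$, then $b(A)\ge mn$.
\item If a line strictly separates $A_1$ from $A_2$, then $b(A_1\cup A_2)\ge b(A_1)+b(A_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take disjoint compact intervals $I_0,\dots,I_m$ in $(0,\infty)$. Let $a_j$ be a monic polynomial of degree $m$ with $m$ simple zeros in $I_j$. It is positive outside $I_j$. For small $t>0$, put
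\[
P(x,y)=\sum_{i=0}^m t^{i^2}a_i(x)\,y^i .
\]
Fix $1\le j\le m-1$ and two consecutive zeros $x'<x''$ of $a_j$. Let $-\sigma$ be the sign of $a_j$ between them, and consider the rectangle
\[
x'\le x\le x'',\qquad y=\sigma t^{-2s},\quad j-1\le s\le j+1 .
\]
On it, $t^{s^2}P=\sum_i\sigma^it^{(i-s)^2}a_i(x)$. The terms $i=j\pm1$ both have the sign $\sigma^{j+1}$, and they dominate the terms with $|i-j|\ge2$. The term $i=j$ vanishes on the vertical sides, and is dominated on the horizontal sides. At $s=j$, $x=(x'+x'')/2$, it is the dominant term, and its sign is $-\sigma^{j+1}$. The rectangle is therefore an island. These $(m-1)^2$ rectangles are disjoint, because $\sigma$ alternates along $I_j$.

(2) The monomials $X,Y$ with exponents $u,v$ are coordinates on the positive quadrant. Take $P=p(X)^2+q(Y)^2-\eps$, where $p$ and $q$ have degrees $m$ and $n$ and only simple positive zeros. For small $\eps>0$, there are disjoint islands around the $mn$ common zeros.

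(3) Let $u\cdot k-c$ be negative for $k\in A_1$ and positive for $k\in A_2$, with $u\ne0$. Given $P_i$ with exponents in $A_i$, put
\[
P_t(x,y)=P_1(x,y)+t^{-c}P_2(t^{u_1}x,t^{u_2}y).
\]
As $t\to0$, we have $P_t\to P_1$ and $t^cP_t(t^{-u_1}x,t^{-u_2}y)\to P_2$, locally uniformly in $(\R\setminus\{0\})^2$. Thus $P_t$ inherits given finite families of islands from $P_1$ and from $P_2$. The second family leaves every compact set, so the two are disjoint for small $t$.
\end{proof}

We denote Lebesgue measure by $|\cdot|$.

\begin{lemma}\label{L-patch}
Let $S\subset\R^2$ be a bounded open set. Either let $\sigma=|S|$, or let $\sigma=|S\setminus\Theta|+\frac12|\Theta|$, where $\Theta$ is a closed triangle with two sides contained in $S$ and parallel to the vectors of a basis of $\Z^2$. For every $\eps>0$ there is a compact set $S_0\subset S$ such that
\[
b(\Z^2\cap LS_0)\ge(\sigma-\eps)L^2\quad\text{for all large }L .
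\]
\end{lemma}

\begin{proof}
In the first case, take the squares of a fine grid which lie in $S$, and shrink each of them slightly. They can be split off from one another by successive vertical and horizontal lines. Apply Lemma~\ref{L-blocks}(1) and (3).

In the second case, write the two sides as $z+[0,s]u$ and $z+[0,s']v$, so that $|\Theta|=ss'/2$. The triangle $L\Theta$ contains a translate of the set in Lemma~\ref{L-blocks}(2), at bounded distance from these two sides, with $2m=sL-O(1)$ and $2n=s'L-O(1)$. This set gives $\frac12|\Theta|L^2-O(L)$ islands. Let $H_1,H_2,H_3$ be the open half-planes which are bounded by the sides of $\Theta$ and do not meet $\Theta$. Apply the first case to the open sets
\[
(S\cap H_3)\setminus\overline{H_1\cup H_2},\qquad (S\cap H_2)\setminus\overline{H_1},\qquad S\cap H_1 ,
\]
whose total area is $|S\setminus\Theta|$. Add the three resulting sets of exponents in this order. Each is strictly separated by a line from all the exponents chosen before it, so that Lemma~\ref{L-blocks}(3) applies.
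\end{proof}

Only two sides of $\Theta$ need to lie in $S$. There is thus a gain whenever more than half of $\Theta$ lies outside $S$.

\section{Trigonometric polynomials with prescribed frequencies}\label{S-trig}

\subsection{Density of islands}

A \emph{trigonometric polynomial} is a real-valued finite sum $T(z)=\sum c_\xi e^{i\xi\cdot z}$ on $\R^2$, with arbitrary frequencies $\xi\in\R^2$. A family of disjoint islands of $T$ is \emph{uniform} if the diameters are bounded and the depths are bounded away from zero. If $n(R)$ of its islands lie in the disc $\{|z|<R\}$, its \emph{density} is
\[
\liminf_{R\to\infty}\ 4\pi^2\,\frac{n(R)}{\pi R^2}\,.
\]
For a symmetric set $K=-K\subset\R^2$, let $D(K)$ be the supremum of the densities of uniform families, over all $T$ with frequencies in $K$. We set $D(\emptyset)=0$. The function $D$ is increasing and invariant under $O(2)$, and $D(sK)=s^2D(K)$.

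Call a closed triangle $\Theta$ \emph{admissible} for an open set $S$ if two of its sides are contained in $S$, and are parallel to the vectors of a basis of some rectangular lattice $s\Z\times s'\Z$. This notion is preserved by translations, by diagonal linear maps, and by the exchange of the coordinates. The \emph{excess} of $S$ is
\[
\exc(S)=\sup\Big(\{0\}\cup\big\{\tfrac12|\Theta|-|\Theta\cap S| : \Theta\text{ admissible for }S\big\}\Big).
\]

\begin{lemma}[Adding a segment]\label{L-seg}
Let $K$ and $K'$ be bounded symmetric sets, and let $\omega>0$. Assume that $K'+(\{0\}\times[-\omega,\omega])\subset K$. For $j>0$, let $\nu(j)$ be the measure of the set of $\xi_1$ over which the vertical section of the interior of $K$ has measure greater than $j$. Then, for every open set
\[
S\subset\{(\alpha,j): 0<j<2\omega,\ 0<\alpha<\nu(j)\},
\]
we have $D(K)\ge D(K')+|S|+\exc(S)$.
\end{lemma}

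\begin{proof}
Fix a trigonometric polynomial $T'$ with frequencies in $K'$, and a uniform family of islands of $T'$, of density $d'$. We allow $T'=0$, $d'=0$. Let $\sigma=|S|$, or $\sigma=|S\setminus\Theta|+\frac12|\Theta|$ with $\Theta$ admissible. We may assume that the lattice attached to $\Theta$ is $\kappa^{-1}\Z\times\kappa\Z$, and we take $\kappa=1$ if there is no triangle. Fix $\eps>0$. For large $L$, put
\[
L_1=\kappa L,\qquad L_2=L/\kappa,\qquad m=\lfloor\omega L_2\rfloor,\qquad X=z_1/L_1,\qquad Y=z_2/L_2 .
\]

\step1 Apply Lemma~\ref{L-patch} to the image of $S$ under $(\alpha,j)\mapsto(\kappa\alpha,j/\kappa)$. We get a polynomial $P=\sum c_{\alpha j}X^\alpha Y^j$ with at least $(\sigma-\eps)L^2$ disjoint islands. For its exponents, the points $(\alpha/L_1,j/L_2)$ lie in a compact set $S_0\subset S$ which does not depend on $L$. Define
\[
n_k=\#\{l\in\Z:(k/L_1,l/L_2)\in K\},\qquad A_j=\{k\in\Z:n_k>j\}.
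\]
For large $L$, every exponent $(\alpha,j)$ of $P$ satisfies
\begin{equation}\label{E-room}
j<2m\quad\text{and}\quad\alpha<\#A_j .
\end{equation}
The first inequality is clear. For the second, let $(\alpha_0,j_0)\in S$. The interior of $K$ contains a finite union of rectangles whose sections have measure greater than $j_0$ over a set of measure greater than $\alpha_0$. Hence, for large $L$, more than $\alpha_0L_1$ of the integers $n_k$ exceed $j_0L_2$. Finitely many quadrants $\{\alpha<\alpha_0,\ j<j_0\}$ cover $S_0$, and \eqref{E-room} follows.

\step2 Given $r$ distinct integers $k$ and $0\le\alpha<r$, some complex combination of the $e^{ikX}$ equals $X^\alpha+O(X^{\alpha+1})$ at $0$, by the Vandermonde determinant. The set $A_j$ is symmetric, so we may take real parts. By \eqref{E-room}, for each $s>0$ there are thus real trigonometric polynomials $a_j(X)$, with frequencies in $A_j$, such that $a_j(sX)\to\sum_\alpha c_{\alpha j}X^\alpha$ locally uniformly as $s\to0$. Fix $s$ so small that
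\[
Q(X,Y)=\sum_{j<2m}a_j(X)\,Y^j
\]
has at least $(\sigma-\eps)L^2$ disjoint islands in the strip $|X|<\pi$.

For each $k\in A_j$, apply the same remark in the variable $Y$. This gives real $2\pi$-periodic trigonometric polynomials $G_j(X,Y)$ which, as functions of $z$, have their frequencies in $K$, and which satisfy $G_j=a_j(X)Y^j+O(Y^{j+1})$ uniformly in $X$.

\step3 For $\theta,t\in(0,1)$, set
\[
T=(1-\cos Y)^m\,T'+\theta\sum_{j<2m}t^{2m-1-j}G_j .
\]
Its frequencies lie in $K$. Discard the islands of $T'$ which come within distance $1$, in the variable $z$, of the lines $\{Y\in2\pi\Z\}$. The islands are disjoint and of bounded diameter. Each contains a disc of fixed radius, since $T'$ is Lipschitz. We therefore lose a density $O(1/L)$. On the remaining islands, $(1-\cos Y)^m$ has a positive lower bound. They form a uniform family of islands of $T$ if $\theta$ is small enough, independently of $t$. Fix such a $\theta$.

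As $t\to0$, the function $t^{1-2m}\,T(X+2\pi k,\,tY+2\pi l)$ tends to $\theta Q(X,Y)$, uniformly for bounded $Y$ and $(k,l)\in\Z^2$. For small $t$ we thus get a second uniform family of islands, within distance $1$ of the lines. It has at least $(\sigma-\eps)L^2$ islands for each period rectangle, of area $4\pi^2L^2$. Hence $D(K)\ge d'-O(1/L)+\sigma-\eps$.
\end{proof}

Take $K'=\emptyset$ and $\omega$ large, and note that $\int\nu$ is the area of the interior of $K$. By monotonicity, $K$ need not be bounded in the resulting statement.

\begin{corollary}\label{C-area}
For every symmetric open set $K$, we have $D(K)\ge|K|$.
\end{corollary}

\subsection{A disc with bumps}

For a unit vector $n$ and $\eta,\rho>0$, let
\begin{equation}\label{E-bump}
W(n,\eta,\rho)=\big\{\xi\in\R^2:\ |\xi|^2<1+(\eta-\rho\,|\xi\wedge n|)_+^2\big\}.
\end{equation}
For small $\eta$, this is the unit disc with two bumps at $\pm n$, of half-width $\eta/\rho$ and height about $\eta^2/2$. Define a function $c\ge0$ by
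\begin{equation}\label{E-c}
c(\rho)=\begin{cases}
0&\text{if }\rho\le1,\\[2pt]
\dfrac1{48\,k^3(\rho^2-1)^2}&\text{if }1<\rho<10,\\[8pt]
1/60&\text{if }\rho\ge10,
\end{cases}
\end{equation}
where $k$ is the least positive integer with $1+1/k<\rho$.

\begin{lemma}\label{L-tri}
Let $f_\rho(x)=-\frac12x^2+\frac12(1-\rho x)_+^2$, and let $\Sigma_\rho=\{(x,y):0<x<1,\ y<f_\rho(x)\}$. Then $\exc(\Sigma_\rho)\ge c(\rho)$.
\end{lemma}

\begin{proof}
The triangles below become admissible after a translation by $(\eps^2,-\eps)$, with $\eps>0$ arbitrarily small.

Let $1<\rho<10$. On $[0,1/\rho]$, the graph of $f_\rho$ is an arc of a parabola, with $f_\rho''=\rho^2-1>0$, and its slope increases from $-\rho$ to $-1/\rho$. Let $\Theta$ be bounded by the tangents of slopes $-1-1/k$ and $-1$, and by the chord joining their points of contact. The vectors $(1,-1-1/k)$ and $(1,-1)$ form a basis of $\Z\times\frac1k\Z$. The abscissas of the points of contact differ by $\ell=1/(k(\rho^2-1))$. We have $|\Theta|=(\rho^2-1)\ell^3/8$, and one third of $\Theta$ lies below the parabola. So $\frac12|\Theta|-|\Theta\cap\Sigma_\rho|=|\Theta|/6=c(\rho)$.

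Let $\rho\ge10$. Take the triangle with vertices $(0,\frac12)$, $(0,-\frac18)$, $(\frac12,-\frac18)$, whose area is $\frac5{32}$. The part of $\Sigma_\rho$ above the line $y=-\frac18$ has area $\frac1{24}+\frac1{6\rho}$. Finally, $\frac5{64}-\frac1{24}-\frac1{60}>\frac1{60}$.
\end{proof}

\begin{proposition}\label{P-bumps}
Let $n_1,\dots,n_q$ be unit vectors, no two of them parallel, and let $t_i,\rho_i>0$. Put $K(a)=\bigcup_iW(n_i,a/t_i,\rho_i)$. Then
\[
\liminf_{a\to0}\frac{D(K(a))-\pi}{a^3}\ \ge\ \sum_{i=1}^q\frac1{t_i^3}\Big(\frac2{3\rho_i}+4c(\rho_i)\Big).
\]
\end{proposition}

\begin{proof}
We rebuild $K(a)$ one bump at a time. Throughout, $a$ is small.

\step1 Put $\eta_i=a/t_i$ and $\omega_i=\eta_i\max(1,1/\rho_i)$. In orthonormal coordinates with $n_i=(1,0)$, define
\begin{gather*}
\varphi_i(s)=\sqrt{1-s^2+(\eta_i-\rho_i|s|)_+^2}\,,\qquad I_i=\{0\}\times[-\omega_i,\omega_i],\\
C_i=\{\xi:\ |\xi_2|\le\omega_i,\ \varphi_i(\omega_i)\le\xi_1\le\varphi_i(\xi_2)\}.
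\end{gather*}
On $[0,\omega_i]$, the function $\varphi_i$ is decreasing, with Lipschitz constant $O(a)$, and $\varphi_i(\omega_i)=\sqrt{1-\omega_i^2}$. Uniformly for bounded $x\ge0$,
\begin{equation}\label{E-limit}
\eta_i^{-2}\big(\varphi_i(\eta_ix)-1\big)\to f_{\rho_i}(x)\quad\text{as }a\to0 .
\end{equation}
Each bump therefore adds an area $\eta_i^3/(3\rho_i)+o(a^3)$ to the disc, and
\begin{equation}\label{E-areaK}
|K(a)|=\pi+\sum_i\frac{2\eta_i^3}{3\rho_i}+o(a^3).
\end{equation}
Let $Q$ be the set of $\xi$ in the closed unit disc with $|\xi\cdot n_i|\le\varphi_i(\omega_i)$ for all $i$. The closure of $K(a)$ is the union of $Q$ and of the disjoint caps $\pm C_i$.

\step2 The convex body $Q$ has, for each $i$, two opposite edges which are translates of $I_i$. Hence $Q=Q_0+I_1+\dots+I_q$ for a symmetric convex body $Q_0$. Put $Q_j=Q_0+I_1+\dots+I_j$. For $i\le j$, the edges of $Q_j$ with normals $\pm n_i$ are translates of $I_i$. Let $K_j$ be $Q_j$ with translates of the caps $\pm C_i$, $i\le j$, attached along these edges. Then $K_0=Q_0$ and $K_q=\overline{K(a)}$. We claim that
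\begin{equation}\label{E-incl}
K_{j-1}+I_j\subset K_j .
\end{equation}
Let $C$ be a cap of $K_{j-1}$, with base $F$ and outer normal $n$. Let $z$ be the endpoint of $I_j$ with $z\cdot n>0$. The corresponding cap of $K_j$ is $C+z$. The direction of $z$ is fixed and transversal to $F$, while the top of $C$ has slope $O(a)$. So, for $\xi\in C$, the point $\xi-sz$ stays in $C$ until it reaches $F$, at some $s=s_0\ge0$. The points of $\xi+I_j$ are the $\xi+z-sz$, $0\le s\le2$. They lie in $C+z$ if $s\le s_0$, and in $F+I_j\subset Q_j$ otherwise. This proves \eqref{E-incl}.

\step3 Apply Lemma~\ref{L-seg} to $K_j$ and $K_{j-1}$, in the coordinates where $n_j=(1,0)$. We drop the index $j$ from $\eta,\rho,\omega,\varphi$. Let $H=2-O(a)$ be the width of $Q_{j-1}$ in the direction $n_j$. The vertical sections of $Q_j$ have length at least $2\omega$. We can therefore take
\[
S=\big\{(\alpha,s):\ 0<s<2\omega,\ 0<\alpha<H+2\big(\varphi(s/2)-\varphi(\omega)\big)\big\}.
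\]
Its area is $2\omega H+2|C_j|=|Q_j|-|Q_{j-1}|+2|C_j|$. Make the change of variables $s=2\eta x$, $\alpha=H+2(1-\varphi(\omega))+2\eta^2y$, whose Jacobian is $4\eta^3$. Over $0<x<1$, the set $S$ becomes
\[
y_0(a)<y<\eta^{-2}(\varphi(\eta x)-1),\qquad\text{where } y_0(a)\to-\infty .
\]
By \eqref{E-limit}, a triangle admissible for $\Sigma_\rho$ is admissible for this set when $a$ is small, and the areas of the intersections converge. Lemma~\ref{L-tri} gives $\exc(S)\ge4\eta^3(c(\rho)-o(1))$.

Summing over $j$, and using $D(Q_0)\ge|Q_0|$, we obtain
\[
D(K_q)\ge|K(a)|+\sum_j4\eta_j^3c(\rho_j)-o(a^3).
\]
Since $sK_q\subset K(a)$ for all $0<s<1$, we have $D(K(a))\ge D(K_q)$. We conclude with \eqref{E-areaK}.
\end{proof}

\section{Sums of eigenfunctions outside a ball}\label{S-ball}

\subsection{Result}

Let $\iota$ be the injectivity radius of $M$. Fix $p\in M$ and $0<a<\iota$. Let $B=B(p,a)$ be the open geodesic ball, and $E=M\setminus\overline B$. We identify $TM$ with $T^*M$.

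For $x\in E$, let $K_x\subset T_xM$ consist of the open unit disc, and of the vectors $\xi$ with $|\xi|\ge1$ for which there exists $t\in\R$ such that
\begin{equation}\label{E-Kx}
\dist\big(p,\exp_x(t\xi/|\xi|)\big)+|t|\sqrt{1-|\xi|^{-2}}<a .
\end{equation}
Each $K_x$ is symmetric, and $\cK=\bigcup_{x\in E}K_x$ is open in $TM$. A trigonometric polynomial has finitely many frequencies, so $x\mapsto D(K_x)$ is lower semicontinuous. By Corollary~\ref{C-area}, $D(K_x)\ge\pi$.

\begin{proposition}\label{P-trans}
We have
\[
\cR(M)\ \ge\ \frac1{\pi|M|}\int_ED(K_x)\,dx .
\]
\end{proposition}

Letting $a\to0$, we obtain a first consequence.

\begin{corollary}\label{C-one}
Every closed surface satisfies $\cR(M)\ge1$.
\end{corollary}

\subsection{Approximation of oscillating functions}

A band-limited function can oscillate faster than its highest frequency, provided that it is very large elsewhere. This is known as superoscillation, see \cite{Kem}. We quantify it by means of the Klein--Gordon equation with imaginary mass. Its supports propagate at speed one, although its wave packets move faster, a contrast which is known in the physics literature \cite{AKS,ARS}.

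We use the semiclassical calculus of \cite[Chap.~8, 14 and 15]{Zw}, with $h=1/\mu$ and $P=-h^2\Delta$. We need two facts.
\begin{itemize}
\item For $f\in C_c^\infty(\R)$, the operator $f(P)$ is an $h$-pseudodifferential operator of order $-\infty$, with principal symbol $f(|\xi|^2)$. In particular, it is pseudolocal modulo $O(h^\infty)$.
\item (Egorov) For real $q\in C_c^\infty(\R)$ and fixed $s$, the map $A\mapsto e^{isq(P)/h}Ae^{-isq(P)/h}$ preserves the compactly microlocalized operators. It composes the principal symbol with the time $s$ Hamiltonian flow of $q(|\xi|^2)$.
\end{itemize}

\begin{lemma}\label{L-approx}
Let $A\in C_c^\infty(E)$, and let $\psi$ be smooth and real near $\supp A$. Assume that $\nabla\psi(x)\in K_x$ and $|\nabla\psi(x)|\ne1$ for all $x\in\supp A$. Then there are $w_h\in V_{1/h}\otimes\mathbb C$ such that
\[
\sup_{M\setminus B}\big|Ae^{i\psi/h}-w_h\big|=O(h^\infty).
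\]
\end{lemma}

\begin{proof}
By the theorems of Hahn--Banach and Riesz, the distance to be estimated equals $|\int Ae^{i\psi/h}\,du|$, where $u=u_h$ is a complex measure on $M\setminus B$, of total variation at most $1$, which annihilates $V_{1/h}$. As a distribution on $M$, $u$ vanishes in $B$, is bounded in $H^{-2}(M)$, and involves only eigenvalues greater than $h^{-2}$.

The semiclassical wave front set of $Ae^{i\psi/h}$ is a compact subset of the symmetric set $\cK\cap\{|\xi|\ne1\}$. It thus suffices to show that no point $(x_0,\xi_0)$ of this set belongs to $\mathrm{WF}_h(u)$.

If $|\xi_0|<1$, take $f\in C_c^\infty((-\infty,1))$ with $f(|\xi_0|^2)=1$. Then $f(P)u=0$, and $f(P)$ is elliptic at $(x_0,\xi_0)$.

Assume that $|\xi_0|>1$, and let $t$ be as in \eqref{E-Kx}. Put
\[
y=\exp_{x_0}(t\xi_0/|\xi_0|),\qquad s=t\sqrt{1-|\xi_0|^{-2}},
\]
so that $y\in B(p,a-|s|)$. On the orthogonal complement of $V_{1/h}$, the operator $\Omega=(-\Delta-h^{-2})^{1/2}$ is positive and self-adjoint. Hence
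\[
v_0=\cos(s\Omega)u\qquad\text{and}\qquad v_1=\Omega^{-1}\sin(s\Omega)u
\]
are bounded in $H^{-2}(M)$, uniformly in $h$. They are the values at time $s$ of the solutions of
\[
\partial_s^2v-\Delta v-h^{-2}v=0
\]
with Cauchy data $(u,0)$ and $(0,u)$. Supports propagate at speed at most one, whatever the term of order zero. So $v_0$ and $v_1$ vanish in $B(p,a-|s|)$.

Take $f\in C_c^\infty((1,\infty))$ with $f(|\xi_0|^2)=1$. Take a real $q\in C_c^\infty(\R)$ with $q(\sigma)=\sqrt{\sigma-1}$ near $\supp f$, and put $U=e^{-isq(P)/h}$. On the range of $f(P)$ we have $\Omega=q(P)/h$, so that
\[
f(P)Uu=f(P)v_0-ih^{-1}(qf)(P)v_1 .
\]
Let $\zeta\in C_c^\infty(B(p,a-|s|))$ with $\zeta(y)=1$. By pseudolocality,
\[
U^{-1}\zeta f(P)U\,u=O_{L^2}(h^\infty).
\]
Where $f(|\xi|^2)\neq0$, the flow of $q(|\xi|^2)$ follows the geodesics at speed $(1-|\xi|^{-2})^{-1/2}$. At time $s$ it takes $(x_0,\xi_0)$ to a point over $y$. By Egorov's theorem, $U^{-1}\zeta f(P)U$ is elliptic at $(x_0,\xi_0)$. Hence $(x_0,\xi_0)\notin\mathrm{WF}_h(u)$.
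\end{proof}

\subsection{Proof of Proposition~\ref{P-trans}}

Let $d$ be continuous with compact support in $E$, and $0\le d(x)<D(K_x)$ for all $x\in E$. By lower semicontinuity, it suffices to prove the inequality with $d$ in place of $D(K_x)$.

For $x\in E$, choose a trigonometric polynomial $T_x$ on $T_xM$, with frequencies in $K_x$, which has a uniform family of islands of density $d_x>d(x)$. After a slight dilation, no frequency has length $1$. Let $z$ be normal coordinates centred at $x$. For all small $r$, the disc $O=\{|z|\le r\}$ satisfies $\pi r^2d_x\ge\int_Od$. Moreover, for each frequency $\xi$ of $T_x$, the phase $\psi=\xi\cdot z$ satisfies the assumptions of Lemma~\ref{L-approx} near $O$.

By Vitali's covering theorem, there are finitely many disjoint discs $O_i$ of this kind, with centres $x_i$ and radii $r_i$, such that $\sum_i\int_{O_i}d\ge\int_Ed-\eps$. Take real cut-off functions $A_i$, equal to $1$ on $O_i$, with disjoint supports close to the $O_i$. Put
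\[
F_h=\sum_iA_i\,T_{x_i}(z/h),
\]
each term being written in its own coordinates. By Lemma~\ref{L-approx}, and taking real parts, there are $w_h\in V_{1/h}$ with $w_h-F_h\to0$ uniformly on $E$. The depths of our islands are bounded below. So, for small $h$, those of $T_{x_i}$ which lie in $\{|z|<r_i/h\}$ give islands of $w_h$. Therefore
\[
\liminf_{h\to0}h^2\beta_0(w_h)\ge\frac1{4\pi^2}\sum_i\pi r_i^2d_{x_i}\ge\frac1{4\pi^2}\Big(\int_Ed-\eps\Big).
\]
Since $h^2N(1/h)\to|M|/4\pi$, Proposition~\ref{P-trans} is proved.\hfill$\square$

\section{Counterexamples on closed surfaces}\label{S-main}

\subsection{A general criterion}

Fix $p\in M$. For a unit vector $\theta\in T_pM$, let $\gamma_\theta(t)=\exp_p(t\theta)$. Let $J_\theta$ be the scalar Jacobi field along $\gamma_\theta$ with $J_\theta(0)=0$ and $J_\theta'(0)=1$. Put
\[
\rho(t,\theta)=|J_\theta(t)|/t,\qquad\tau(\theta)=\inf\{t>0:\gamma_\theta(t)=p\}\in[2\iota,\infty].
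\]
The function $\tau$ is lower semicontinuous. The map $(t,\theta)\mapsto\gamma_\theta(t)$ has Jacobian $\rho t$, which is positive almost everywhere. We call the pair $(t,\theta)$, or the arc $\gamma_\theta|_{[0,t]}$, \emph{primitive} if $0<t<\tau(\theta)/2$. With $c$ as in \eqref{E-c}, define
\[
G(p)=\iint_{0<t<\tau(\theta)/2}\rho\,c(\rho)\,\frac{dt\,d\theta}{t^2}\ \in[0,\infty].
\]

\begin{proposition}\label{P-crit}
If $\displaystyle 3\,G(p)>\int\frac{d\theta}{\tau(\theta)}$ for some $p\in M$, then $\cR(M)>1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{P-trans}, it suffices to show that
\begin{equation}\label{E-goal}
\liminf_{a\to0}\frac1{a^3}\Big(\int_E\big(D(K_x)-\pi\big)\,dx-\pi|B|\Big)\ \ge\ 4\,G(p)-\frac43\int\frac{d\theta}{\tau(\theta)}\,.
\end{equation}
Fix a small $\delta>0$, and write $r=\dist(p,x)$. We treat the regions $r<\delta$ and $r>\delta$ separately. The constants $C_i$ depend only on $M$.

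\step1 \emph{Near the ball.} Let $a<r<\delta$, and write $p=\exp_x(re)$ with $|e|=1$. By the Gauss lemma, in normal coordinates at $x$ the metric is at most $|dz|^2+C_1|z\wedge dz|^2$. We apply this along the straight segment from $re$ to $v$, and get
\begin{equation}\label{E-dist}
\dist(p,\exp_xv)^2\le|v-re|^2+C_1r^2|v\wedge e|^2\qquad(|v|\le2\delta).
\end{equation}
Put $a'=(1-C_1r^2)a$, $b=a-a'$ and $v'=(r-b)e$. If $z=v-v'$ satisfies $0<|z|\le a'$, then
\[
(b+|z|)^2-|v-re|^2=2b\,(|z|+z\cdot e)\ge b\,\frac{|z\wedge e|^2}{|z|}\ge C_1r^2|v\wedge e|^2 .
\]
Together with \eqref{E-dist}, this gives
\begin{equation}\label{E-depth}
a-\dist(p,\exp_xv)\ge a'-|v-v'|\qquad\text{for }|v-v'|\le a'.
\end{equation}

The disc $\{|v-v'|\le a'\}$ is seen from the origin under a half-angle $\eta$, with
\[
\tan\eta=\frac{a'}{\sqrt{(r-a)(r-a+2a')}}\ge(1-C_1r^2)\,\frac a{\sqrt{r^2-a^2}}\,.
\]
Consider a ray from the origin which makes an angle $\phi\in[0,\eta)$ with $e$. It meets the radius joining $v'$ to the nearer point of tangency at a point $v$, and $a'-|v-v'|=|v|\sin(\eta-\phi)$. By \eqref{E-depth}, condition \eqref{E-Kx} holds with $t=|v|$ for all $\xi$ on this ray such that $1\le|\xi|<1/\cos(\eta-\phi)$. Put $\Phi(s)=s-\arctan s$. Integrating in polar coordinates, and using Corollary~\ref{C-area}, we find
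\[
D(K_x)-\pi\ge|K_x|-\pi\ge2(\tan\eta-\eta)=2\,\Phi(\tan\eta).
\]
From $\Phi'(s)=s^2/(1+s^2)$ we get $\Phi(s)\le s^3/3$, and $\Phi(\kappa s)\ge\kappa^3\Phi(s)$ for $0\le\kappa\le1$. The area element is at least $(1-C_2r^2)\,r\,dr\,d\theta$. Writing $\Phi_r=\Phi(a/\sqrt{r^2-a^2})$, we have therefore
\[
\int_{a<r<\delta}\big(D(K_x)-\pi\big)dx\ge4\pi\int_a^\delta(1-C_3r^2)\,\Phi_r\,r\,dr .
\]
A change of variable and an integration by parts give
\[
\int_a^\infty\Phi_r\,r\,dr=a^2\int_0^\infty\frac{\Phi(s)}{s^3}\,ds=\frac{\pi a^2}4 .
\]
Moreover, splitting the last integral below at $r=2a$,
\[
\int_\delta^\infty\Phi_r\,r\,dr\le\frac{a^3}{3\sqrt{\delta^2-a^2}}\,,\qquad\int_a^\delta\Phi_r\,r^3dr\le\pi a^4+a^3\delta .
\]
Since $|B|=\pi a^2+O(a^4)$, the terms of order $a^2$ cancel, and
\begin{equation}\label{E-near}
\liminf_{a\to0}\frac1{a^3}\Big(\int_{a<r<\delta}\big(D(K_x)-\pi\big)dx-\pi|B|\Big)\ge-\frac{4\pi}{3\delta}-C_4\delta .
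\end{equation}

\step2 \emph{Away from the ball.} Let $x$ be a regular value of $\exp_p$ with $r>\delta$. Take finitely many distinct primitive pairs $(t_i,\theta_i)$ with $\gamma_{\theta_i}(t_i)=x$. Put $n_i=-\gamma_{\theta_i}'(t_i)$ and $\rho_i=\rho(t_i,\theta_i)>0$.

No two of the $n_i$ are parallel. Indeed, let $i\ne j$ and $t_i\le t_j$. If $n_i=n_j$, then $t_i<t_j$ and $\gamma_{\theta_j}(t_j-t_i)=p$. If $n_i=-n_j$, then $\gamma_{\theta_j}(t_j+t_i)=p$. Both contradict $\tau(\theta_j)>2t_j$.

The Wronskian of two Jacobi fields is constant, so $\rho_i$ is unchanged when the arc is reversed. For a unit vector $n$ tending to $n_i$, it follows that
\[
\dist(p,\exp_x(t_in))=(1+o(1))\,t_i\rho_i\,|n\wedge n_i| .
\]
Fix $\eps\in(0,1)$. Let $\xi\in W(n_i,(1-\eps)a/t_i,\rho_i)$, with $|\xi|\ge1$ and $\xi\cdot n_i>0$. By \eqref{E-bump},
\[
t_i\rho_i\,|\xi\wedge n_i|+t_i\sqrt{|\xi|^2-1}<(1-\eps)a .
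\]
For small $a$, this implies \eqref{E-Kx} with $t=t_i$. By symmetry, $K_x$ contains all the sets $W(n_i,(1-\eps)a/t_i,\rho_i)$. Apply Proposition~\ref{P-bumps}, let $\eps\to0$, and exhaust the primitive arcs from $p$ to $x$. We obtain
\[
\liminf_{a\to0}\frac{D(K_x)-\pi}{a^3}\ge\sum_{\substack{(t,\theta)\text{ primitive}\\ \gamma_\theta(t)=x}}\frac1{t^3}\Big(\frac2{3\rho}+4c(\rho)\Big).
\]
By Sard's theorem, this holds for almost every $x$ with $r>\delta$. Fatou's lemma and the area formula now give
\begin{equation}\label{E-far}
\liminf_{a\to0}\frac1{a^3}\int_{r>\delta}\big(D(K_x)-\pi\big)dx\ge\iint_{U_\delta}\Big(\frac23+4\rho\,c(\rho)\Big)\frac{dt\,d\theta}{t^2}\,,
\end{equation}
where $U_\delta$ is the set of primitive pairs with $\dist(p,\gamma_\theta(t))>\delta$.

\step3 \emph{Conclusion.} The set $U_\delta$ is obtained from $\{\delta<t<\tau(\theta)/2\}$ by removing a subset of $\{t\ge\iota\}$. This subset decreases to the empty set as $\delta\to0$. By dominated convergence,
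\[
\frac23\iint_{U_\delta}\frac{dt\,d\theta}{t^2}=\frac{4\pi}{3\delta}-\frac43\int\frac{d\theta}{\tau(\theta)}+o(1)\qquad(\delta\to0).
\]
By monotone convergence, the other term in \eqref{E-far} tends to $4G(p)$. When we add \eqref{E-near} and \eqref{E-far}, the terms in $1/\delta$ cancel. Letting $\delta\to0$ gives \eqref{E-goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{T-curv}}

Since $p$ is non-focal, $\tau=\infty$ almost everywhere. By assumption, $\rho>1$ on a nonempty open set, so $G(p)>0$, and Proposition~\ref{P-crit} applies. If the curvature at $p$ is $-k<0$, then $J_\theta(t)=t+kt^3/6+O(t^4)>t$ for small $t>0$.\hfill$\square$

\subsection{Proof of Theorem~\ref{T-entropy}}

Let $n_T(p,x)$ be the number of geodesic arcs of length at most $T$ from $p$ to $x$. Ma\~n\'e's theorem \cite{Man} states that, for a $C^\infty$ metric on a closed manifold, the topological entropy of the geodesic flow equals
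\[
\lim_{T\to\infty}\frac1T\log\iint_{M\times M}n_T(p,x)\,dp\,dx .
\]
If $\chi(M)<0$, the fundamental group has exponential growth, and the entropy is positive \cite{Din}. In all cases covered by the theorem, $\sup_p\int n_T(p,x)\,dx$ thus grows exponentially. On the other hand, $\int d\theta/\tau\le\pi/\iota$ for all $p$. It suffices to show that $G$ is unbounded.

Let $n_T^*(p,x)$ count the primitive arcs only. Fix $x\ne p$, and group the arcs from $p$ to $x$ according to their tangent line at $x$. Let $\Gamma$ be a geodesic with $\Gamma(0)=x$. The arcs tangent to it correspond to the times $s\in[-T,T]$ with $\Gamma(s)=p$. These times are at least $2\iota$ apart, so a group has at most $1+T/\iota$ elements. If $(t,\theta)$ is a shortest arc of the group, then $\Gamma$ avoids $p$ on $(-t,t)$, so that $t\le\tau(\theta)/2$. The set $\{t=\tau(\theta)/2\}$ has measure zero, and so has its image in $M$. Hence
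\[
n_T(p,x)\le(1+T/\iota)\,n_T^*(p,x)\quad\text{for almost every }x .
\]
By \eqref{E-c}, $\rho\,c(\rho)\ge(\rho-10)/60$ for all $\rho$. For $T>\iota$, the area formula gives
\[
60\,G(p)\ge\iint_{\iota<t<\min(T,\tau/2)}\frac{\rho-10}{t^2}\,dt\,d\theta\ge\frac1{T^3}\int_Mn_T^*(p,x)\,dx-C,
\]
where $C$ depends only on $M$. The supremum over $p$ of the right-hand side tends to infinity with $T$.\hfill$\square$

\subsection{Proof of Theorem~\ref{T-flat}}

We first recall a known property of analytic metrics, compare \cite{SZ}.

\begin{lemma}\label{L-focal}
Assume that the metric is real analytic, and that $p$ is not non-focal. Then there is $T>0$ such that $\gamma_\theta(T)=p$ for all $\theta$, and $\chi(M)>0$.
\end{lemma}

\begin{proof}
The analytic set $\{v\ne0:\exp_pv=p\}$ is uncountable, so it contains an analytic arc. By the Gauss lemma, $|v|$ is equal to a constant $T$ along this arc. By analyticity, $\exp_p$ is constant on the whole circle $|v|=T$. In the universal cover, all the geodesics issued from a lift of $p$ then meet at time $T$. None of them minimizes beyond $T$, so the cover is compact.
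\end{proof}

We turn to the theorem. The implication (3)$\Rightarrow$(1) is Proposition~\ref{P-upper}(1), and (1)$\Rightarrow$(2) follows from Corollary~\ref{C-one}.

Assume (2). By Theorem~\ref{T-entropy}, $\chi(M)=0$. If the metric is analytic, every point is non-focal by Lemma~\ref{L-focal}. The curvature is then nonnegative by Theorem~\ref{T-curv}, and it vanishes by the Gauss--Bonnet formula.

In the smooth case, let $p$ be a non-focal point. By Theorem~\ref{T-curv}, $|J_\theta(t)|\le t$ for all $\theta$ and $t>0$. In the universal cover, the ball of radius $R$ about a lift of $p$ therefore has area at most $\pi R^2$. A theorem of Burago and Ivanov \cite{BI} states that, in the universal cover of a Riemannian torus, the ratio between the volume of such a ball and its Euclidean value has a limit at least $1$ as $R\to\infty$, with equality only for flat metrics. Since $M$ is covered by a torus, it is flat.\hfill$\square$

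\subsection{An application to convex surfaces}

\begin{corollary}\label{C-hyp}
If $M$ is real analytic and has a hyperbolic closed geodesic, then $\cR(M)>1$. This applies to every ellipsoid in $\R^3$ with three distinct axes.
\end{corollary}

\begin{proof}
For a suitable period $L$ of the geodesic $\Gamma$, there are nonzero Jacobi fields with $J_\pm(t+L)=\Lambda^{\pm1}J_\pm(t)$, where $\Lambda>1$. Choose the origin $p=\Gamma(0)$ where neither vanishes, and normalize by $J_\pm(0)=1$. The field $J=J_+-J_-$ vanishes at $0$, and $J(kL)=\Lambda^k-\Lambda^{-k}$ grows exponentially. By Theorem~\ref{T-curv}, it remains to check that $p$ is non-focal.

If not, Lemma~\ref{L-focal} gives $\gamma_\theta(kT)=p$ for all $\theta$ and all $k\ge1$. Hence $J(kT)=0$. Since $\Gamma$ meets $p$ finitely many times in a period, some $kT$ is a multiple of $L$, which is a contradiction.

On an ellipsoid with distinct axes, the ellipse through the umbilics is a hyperbolic closed geodesic, see \cite[\S3.5]{Kli}.
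\end{proof}

\section{Final comments}\label{S-fin}

We have not been able to remove the non-focal assumption from Theorem~\ref{T-curv}. When a geodesic returns to $p$, its bumps overlap, and we count only the largest one. This is the origin of the term $\int d\theta/\tau$. Accordingly, Theorem~\ref{T-flat} leaves open the smooth non-flat metrics with $\chi(M)=0$ which have zero entropy and, through every point, a set of geodesic loops of positive measure.

On the sphere and on the projective plane we obtain necessary conditions, namely zero entropy and $|J_\theta(t)|\le t$ at non-focal points, and not a classification. Nonnegative curvature is also a necessary condition for an analytic metric to have an entire Grauert tube \cite{LS}. It would be interesting to know whether the equality $\cR(M)=1$ characterizes these metrics.

Our nodal domains are stable under perturbation, but we do not control $w$ inside the ball $B$. They may thus be very shallow compared with $\|w\|_{L^2(M)}$, and be ignored by the coarse count of \cite{BPPPSS}. Finally, $\beta(\mu)$ is finite for analytic metrics, by the subanalytic argument used in \cite{Koi}. We do not know whether $\cR(M)$ is finite for a hyperbolic surface.

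\appendix

\section{Flat surfaces and the round sphere}\label{A-flat}

The following bounds come from the classical method of counting critical points algebraically. The second one replaces the bound $8\ell^2$ of \cite[Appendix~A]{BCH} by the conjectured value.

\begin{proposition}\label{P-upper}\leavevmode
\begin{enumerate}
\item On a flat torus or a flat Klein bottle, $\beta(\mu)\le N(\mu)$ for all $\mu$.
\item On the round sphere, a nonzero sum of spherical harmonics of degrees at most $\ell$ has at most $\ell^2+1$ nodal domains. Hence Conjecture~\ref{C-ECP} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that the differentials of the elements of $V_\mu$ span each cotangent space. By Sard's theorem, Morse functions are then dense in $V_\mu$. Given finitely many nodal domains of $w$, each of them contains a local extremum of any function close enough to $w$. A Morse function with $k$ critical points has $(k+\chi(M))/2$ local extrema. It thus suffices to bound $k$.

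\smallskip
\emph{The torus.} Identify the frequency lattice with $\Z^2$. Let $Q$ be the convex hull of the $N=N(\mu)$ frequencies of $V_\mu$. It contains no other lattice point. If $Q$ lies in a line, then $w$ is a trigonometric polynomial of degree at most $(N-1)/2$ in one variable, and $\beta_0(w)\le N$.

Otherwise, $Q$ is a symmetric polygon, with at least four lattice points on its boundary. Pick's formula gives $|Q|\le N-3$. The critical points of a Morse function in $V_\mu$ are isolated common zeros, in $(\mathbb C\setminus\{0\})^2$, of two Laurent polynomials with exponents in $Q$. By the Kouchnirenko--Bernstein theorem \cite{Ber}, there are at most $2|Q|$ such zeros. Hence $\beta_0(w)\le N-3$.

\smallskip
\emph{The Klein bottle.} It is the quotient of a rectangular torus by a glide reflection $(x,y)\mapsto(x+L,-y)$, where $2L$ is the period in $x$. Let $\widetilde N$ be the counting function of the torus at $\mu$. The trace of the glide reflection on the corresponding space is a sum $\sum_{|k|\le k_0}(-1)^k=\pm1$. So $N(\mu)\ge(\widetilde N-1)/2$.

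If the frequencies lie in a line, then all the elements of $V_\mu$ depend only on $x$, or all depend only on $y$. The bound then reduces to counting the zeros of a trigonometric polynomial on a circle, or of a cosine polynomial on an interval. Otherwise, the lift $\widetilde w$ satisfies $\beta_0(\widetilde w)\le\widetilde N-3$. A nodal domain of $w$ has two lifts, unless it contains a M\"obius band. A Klein bottle contains at most two disjoint M\"obius bands. Hence $2\beta_0(w)-2\le\widetilde N-3$, and $\beta_0(w)\le N(\mu)$.

\smallskip
\emph{The sphere.} We may assume that $\ell\ge1$. Let $f$ be a polynomial of degree at most $\ell$ on $\R^3$, whose restriction to the sphere is a Morse function. After a rotation, no critical point lies in $\{x_3=0\}$. Since $x\cdot(x\times\nabla f)=0$, the critical points are isolated complex solutions of
\[
x_1^2+x_2^2+x_3^2=1,\qquad(x\times\nabla f)_1=(x\times\nabla f)_2=0 .
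\]
By B\'ezout's theorem, there are at most $2\ell^2$ of them. So $f$ has at most $\ell^2+1$ local extrema. This number is the first index $n$ with $\lambda_n=\ell(\ell+1)$.
\end{proof}

\begin{remark}\label{R-mult}
In Theorem~\ref{T-flat}(1), the multiplicity of the top eigenvalue has to be counted. On the equilateral torus, in coordinates modulo $2\pi$ adapted to the lattice, the function
\[
1+\cos x+\cos y+\cos(x+y)=4\cos\tfrac x2\,\cos\tfrac y2\,\cos\tfrac{x+y}2
\]
has three nodal domains, and it involves only the eigenvalues $\lambda_1$ and $\lambda_2=\dots=\lambda_7$. Our negative results do not depend on this convention.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKS} Y.~Aharonov, A.~Komar and L.~Susskind. Superluminal behavior, causality, and instability. Phys. Rev. 182 (1969), 1400--1403.

\bibitem{ARS} Y.~Aharonov, B.~Reznik and A.~Stern. Quantum limitations on superluminal propagation. arXiv:quant-ph/9804018.

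\bibitem{Arn} V.~Arnold. Topological properties of eigenoscillations in mathematical physics. Proc. Steklov Inst. Math. 273 (2011), 25--34.

\bibitem{BCH} P.~B\'erard, P.~Charron and B.~Helffer. Non-boundedness of the number of super level domains of eigenfunctions. J. Anal. Math. 146 (2022), 127--164. arXiv:1906.03668.

\bibitem{BH1} P.~B\'erard and B.~Helffer. On Courant's nodal domain property for linear combinations of eigenfunctions, Part~I. Doc. Math. 23 (2018), 1561--1585.

\bibitem{BH2} P.~B\'erard and B.~Helffer. On Courant's nodal domain property for linear combinations of eigenfunctions, Part~II. Springer Proc. Math. Stat. 348 (2021), 47--88.

\bibitem{Ber} D.~Bernstein. The number of roots of a system of equations. Funct. Anal. Appl. 9 (1975), 183--185.

\bibitem{BLS} L.~Buhovsky, A.~Logunov and M.~Sodin. Eigenfunctions with infinitely many isolated critical points. Int. Math. Res. Not. 2020, no.~24, 10100--10113.

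\bibitem{BPPPSS} L.~Buhovsky, J.~Payette, I.~Polterovich, L.~Polterovich, E.~Shelukhin and V.~Stojisavljevi\'c. Coarse nodal count and topological persistence. arXiv:2206.06347.

\bibitem{BI} D.~Burago and S.~Ivanov. On asymptotic volume of tori. Geom. Funct. Anal. 5 (1995), 800--808.

\bibitem{CH} R.~Courant and D.~Hilbert. Methods of mathematical physics, Vol.~I. Interscience, 1953.

\bibitem{Din} E.~Dinaburg. On the relations among various entropy characteristics of dynamical systems. Math. USSR Izv. 5 (1971), 337--378.

\bibitem{GZ} G.~Gladwell and H.~Zhu. The Courant--Herrmann conjecture. Z. Angew. Math. Mech. 83 (2003), 275--281.

\bibitem{Kem} A.~Kempf. Four aspects of superoscillations. arXiv:1803.00062.

\bibitem{Kli} W.~Klingenberg. Riemannian geometry. Second edition, de Gruyter, 1995.

\bibitem{Koi} R.~Koirala. Nested nodal loops for sums of Laplace eigenfunctions. arXiv:2605.18705.

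\bibitem{LS} L.~Lempert and R.~Sz\H{o}ke. Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds. Math. Ann. 290 (1991), 689--712.

\bibitem{Ley} J.~Leydold. On the number of nodal domains of spherical harmonics. Topology 35 (1996), 301--321.

\bibitem{Man} R.~Ma\~n\'e. On the topological entropy of geodesic flows. J. Differential Geom. 45 (1997), 74--93.

\bibitem{SZ} C.~Sogge and S.~Zelditch. Riemannian manifolds with maximal eigenfunction growth. Duke Math. J. 114 (2002), 387--437.

\bibitem{Vir79} O.~Viro. Construction of multicomponent real algebraic surfaces. Soviet Math. Dokl. 20 (1979), 991--995.

\bibitem{Vir} O.~Viro. Patchworking real algebraic varieties. arXiv:math/0611382.

\bibitem{Zw} M.~Zworski. Semiclassical analysis. Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}

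\end{document}
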